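\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathfrak{C}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Cb}{Cb}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\newcommand{\ind}{\mathrel{\ooalign{\hss$\mid$\hss\cr\lower.7ex\hbox{$\smile$}\cr}}}

\begin{document}

\title{Essentially continuous geometries are locally modular}
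\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Some strongly minimal theories in continuous logic interpret no infinite discrete structure. We prove that Zilber's conjecture holds for them in a strong form: their geometries are trivial or locally projective. The division rings that occur are exactly those of characteristic $0$ that are finite-dimensional over their centre and have size at most continuum. More generally, if a continuous theory has no non-algebraic crisp imaginary types, then all of its regular types are locally modular when it is stable, and all of its types of ordinal SU-rank are one-based when it is simple. We also show that a simple theory of finite rank with no such crisp types is stable.
\end{abstract}

\maketitle

\section*{Introduction}

Zilber conjectured that the geometry of a strongly minimal set is trivial, is essentially that of a vector space, or comes from an algebraically closed field. Hrushovski refuted this \cite{Hr93}. Continuous logic, however, has strongly minimal theories of a new kind. The group $(\R,+)$ with the metric $\min(1,|x-y|)$ is strongly minimal and interprets no infinite discrete structure. Hanson \cite[Sec.~5.1]{H1} recognized such theories by their non-compact connected components and classified the groups among them. The known examples are all locally modular, and that work leaves the following open.

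\begin{quest}\label{q:main}
Is there a strongly minimal continuous theory that interprets no infinite discrete structure and is not locally modular? Which geometries do such theories have?
\end{quest}

One might try to build an example by running Hrushovski's construction with copies of $\R$ in place of points. We will show that no construction can succeed, and we will list the division rings that coordinatize the non-trivial geometries.

Our starting point is Hanson's later paper \cite{H2}. Its idea is to replace interpretable discrete structures, which require definable sets, by \emph{crisp imaginary types}, which do not, and to treat the absence of crisp types as a form of connectedness. There the idea is used to verify that a particular simple theory is essentially continuous. We use it in the other direction, to find out what essential continuity forces. The main observation is that the curves of a family that pass through a given generic point form a crisp set. Two nearby curves are interalgebraic, and two interalgebraic curves with a common generic point are equal.

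In Section~\ref{sec:crisp} we turn this into two general statements. In a simple theory, the canonical base of a type of ordinal SU-rank is crisp over a realization of the type, up to interalgebraicity (Theorem~\ref{thm:cb}). In a stable theory, every regular type that is not locally modular produces a non-algebraic crisp type (Theorem~\ref{thm:regular}).

In Section~\ref{sec:trich} we answer Question~\ref{q:main}, and we do so for every minimal type in every stable theory (Theorem~\ref{thm:trich}). Automorphisms that move points inside their connected components give a real linear representation of the geometry. This embeds its division ring in a matrix ring over $\R$, and every division ring with such an embedding occurs.

In Section~\ref{sec:simple} we return to the setting of \cite{H2} and prove that a simple theory of finite rank with no non-algebraic crisp imaginary types is stable and one-based (Theorem~\ref{thm:finite}). So the strictly simple example given there cannot be replaced by one of finite rank. Section~\ref{sec:further} describes some stronger conclusions that we do not prove.

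The closest results in discrete logic are Buechler's dichotomy for weakly minimal types \cite{Bu} and Hrushovski's theorem on unimodular structures \cite{Hr92}, which also deduce local modularity from a hypothesis that does not mention geometry. The form of Theorem~\ref{thm:cb} is modelled on the canonical base property of Pillay and Ziegler \cite{PZ}. The closure operator in Section~\ref{sec:regular} and the passage from linearity to local modularity are standard in discrete stability theory \cite{Pi}.

\subsection*{Notation}

Throughout, $T$ is a complete simple continuous theory and $\C$ is its monster model, with all imaginary sorts. An \emph{element} is a member of one of these sorts, so finite tuples are elements. Parameter sets are small unless we say otherwise, and `formula' includes definable predicates. We write $X_p$ for the complete metric space of realizations of a type $p$. The \emph{components} of $p$ are the connected components of $X_p$. If $p$ is complete, they are all isometric.

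Recall from \cite{BBHU} that $a\in\acl(A)$ if and only if the set of $A$-conjugates of $a$ is compact, that a small type-definable set is compact, and that the distance to a compact $A$-invariant set is given by a formula over $A$. A type is \emph{minimal} if it has SU-rank $1$. A theory is \emph{strongly minimal} if over every set it has exactly one non-algebraic type in the home sort.

\section{Where crisp types come from}\label{sec:crisp}

\begin{defn}[{\cite[Def.~1.1]{H2}}]
A type is \emph{crisp} if any two distinct realizations of it are at distance $1$.
\end{defn}

If distinct realizations of a type are at least $\e$ apart, then the type becomes crisp in the imaginary sort with metric $\min(1,d/\e)$. We make this change without comment. Extensions of crisp types are crisp.

We need the following standard facts. They are proved for hyperimaginaries in \cite{BY03a,BY03b}, and in continuous logic hyperimaginaries are interdefinable with sets of imaginaries \cite{BY05,CH}. For the stable case see also \cite{BU}.

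\begin{fact}\label{f:ind}
Non-forking independence $\ind$ coincides with non-dividing. It satisfies invariance, symmetry, transitivity, monotonicity, extension, and finite and local character, and $a\ind_A a$ if and only if $a\in\acl(A)$. The independence theorem holds over algebraically closed sets. The theory is stable if and only if all types of real tuples over algebraically closed sets are stationary, and then the same is true of all types over such sets.
\end{fact}

The Lascar inequalities for SU-rank are formal consequences of these properties.

\begin{fact}\label{f:cb}
If $B$ is algebraically closed, then $\tp(a/B)$ has a canonical base, a definably closed set $\Cb(a/B)\subseteq B$ with the following properties.
\begin{enumerate}
\item For algebraically closed $C\subseteq B$, we have $a\ind_C B$ if and only if $\Cb(a/B)\subseteq C$. In that case $\Cb(a/C)=\Cb(a/B)$.
\item If $\sigma$ is an automorphism and $\tp(a/B)$ and its image under $\sigma$ have a common non-forking extension, then $\sigma$ fixes $\Cb(a/B)$ pointwise.
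\item If $I$ is an infinite Morley sequence in $\tp(a/B)$, then $\Cb(a/B)\subseteq\acl(I)$. If $T$ is stable, then $\Cb(a/B)\subseteq\dcl(I)$.
\end{enumerate}
\end{fact}

When $B$ is algebraically closed but not small, $\Cb(a/B)$ means $\Cb(a/C)$ for any small algebraically closed $C\subseteq B$ with $a\ind_C B$. Property (1) continues to hold.

\subsection{Ranked types and their components}

\begin{lem}\label{lem:open}
If $a$ forks with $b$ over $A$, then there is $\e>0$ such that every $a'$ with $d(a,a')<\e$ forks with $b$ over $A$.
\end{lem}
\begin{proof}
Let $(b_i)_{i<\omega}$ be an $A$-indiscernible sequence witnessing that $\tp(a/Ab)$ divides. By compactness there are a formula $\varphi(x,y)\geq 0$ over $A$ with $\varphi(a,b)=0$ and an $\eta>0$ such that $\{\varphi(x,b_i)\leq\eta: i<\omega\}$ is inconsistent. By uniform continuity, $\varphi(a',b)\le\eta$ for all $a'$ close enough to $a$.
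\end{proof}

Say that $a$ is \emph{ranked} over $A$ if $\SU(a/A)<\infty$. Equivalently, there is no chain $A\subseteq A_0\subseteq A_1\subseteq\cdots$ such that $a$ forks with $A_{n+1}$ over $A_n$ for all $n$. Finite tuples of ranked elements are ranked, and so are elements algebraic over them. If $a$ is ranked over $A$, then every set $B$ has a finite subset $B_0$ with $a\ind_{AB_0}B$.

\begin{lem}\label{lem:local}
Let $a$ be ranked over $A$ and let $p=\tp(a/A)$. There is $\e>0$ such that any two realizations of $p$ at distance less than $\e$ are interalgebraic over $A$. Consequently $X_p$ is locally compact, and the component of $a$ consists of elements interalgebraic with $a$ over $A$.
\end{lem}
\begin{proof}
Suppose there is no such $\e$. By homogeneity, every $b\in X_p$ then has arbitrarily close points $b'\in X_p$ outside $\acl(Ab)$. By extension, we can also keep $b'$ outside $\acl(ABb)$ for any given $B$.

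We choose $a_n\in X_p\setminus\acl(Aa_{<n})$ and $\delta_n>0$ recursively, starting with $a_0=a$. Since $a_n$ forks with itself over $Aa_{<n}$, Lemma~\ref{lem:open} gives $\delta_n$ such that every point at distance less than $\delta_n$ from $a_n$ forks with $a_n$ over $Aa_{<n}$. We may take $\delta_n\le\delta_{n-1}/2$. Choose $a_{n+1}$ within $\delta_n/4$ of $a_n$. The sequence converges to some $a_\infty\in X_p$ with $d(a_n,a_\infty)\leq\delta_n/2$. So $a_\infty$ forks with $a_n$ over $Aa_{<n}$ for every $n$, and $p$ is not ranked, a contradiction.

The closed ball of radius $\e/2$ about $a$ in $X_p$ is type-definable and contained in $\acl(Aa)$, so it is compact. The interalgebraicity classes in $X_p$ are open, and hence clopen.
\end{proof}

The next proposition shows that, for ranked types, connectedness is the only obstruction to crispness. For strongly minimal theories it is essentially due to Hanson \cite[Sec.~5.1]{H1}.

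\begin{prop}\label{prop:components}
Let $a$ be ranked over $A$. The components of $p=\tp(a/A)$ are compact if and only if $a$ is interalgebraic over $A$ with some $e$ such that $\tp(e/A)$ is crisp.
\end{prop}
\begin{proof}
Suppose the component of $a$ is compact. Since $X_p$ is locally compact, this component has a compact open neighbourhood $U$. Choose $\delta>0$ smaller than the distance from $U$ to $X_p\setminus U$. For $b\in X_p$, let $K(b)$ be the set of points reachable from $b$ by finitely many steps of length at most $\delta$ inside $X_p$. Two of these sets are either equal or at distance at least $\delta$. The set $K(a)$ is closed and contained in $U$, so it is compact. As it is $Aa$-invariant, $d(y,K(a))$ is given by a formula over $Aa$. Let $e$ be the canonical parameter of this formula. The distance between two $A$-conjugates of $e$ is the Hausdorff distance between the corresponding sets $K(b)$, so $\tp(e/A)$ is crisp. Moreover $e\in\dcl(Aa)$, and $a\in\acl(Ae)$ because $K(a)$ is compact.

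Conversely, suppose $e$ is given. For $b\in X_p$, let $Z(b)=\{e':be'\equiv_A ae\}$, a finite set. We claim that $Z(b)\subseteq Z(a)$ for all $b$ close enough to $a$. Otherwise there are $b$ arbitrarily close to $a$ and $e'\in Z(b)$ with $d(e',Z(a))\geq 1$, and compactness gives $e'\in Z(a)$ with $d(e',Z(a))\geq 1$. All the sets $Z(b)$ have the same size, so by homogeneity $Z$ is locally constant. The component of $a$ is therefore a closed subset of the compact set $\{b:be\equiv_A ae\}$.
\end{proof}

\subsection{Canonical bases}

\begin{lem}\label{lem:rigid}
Let $B$ be algebraically closed and not necessarily small. If an automorphism $\sigma$ fixes $a$ and maps $B$ onto itself, then it fixes $\Cb(a/B)$ pointwise.
\end{lem}
\begin{proof}
Take a small algebraically closed $C\subseteq B$ with $a\ind_C B$. Applying $\sigma$ gives $a\ind_{\sigma C}B$. So $\tp(a/C\cup\sigma C)$ is a common non-forking extension of $\tp(a/C)$ and of its image $\tp(a/\sigma C)$. Apply Fact~\ref{f:cb}(2).
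\end{proof}

\begin{thm}\label{thm:cb}
Let $a$ be ranked over $A$, let $B\supseteq A$ be algebraically closed, and let $c=\Cb(a/B)$. There is $e\in c$ such that $c\subseteq\acl(Ae)$ and $\tp(e/Aa)$ is crisp.
\end{thm}
\begin{proof}
Since $a$ is ranked, there is $e\in c$ with $a\ind_{Ae}c$, and hence $a\ind_{Ae}B$. Put $C=\acl(Ae)$. By Fact~\ref{f:cb}(1), $c\subseteq C$ and $c=\Cb(a/C)$.

We check that $e$ is ranked over $A$. Let $(a_i)_{i\le\omega}$ be a Morley sequence in $\tp(a/C)$ and let $C'=\acl(Aa_{<\omega})$. By Fact~\ref{f:cb}(3), $C\subseteq C'$. Since $a_\omega\ind_C C'$, we have $\Cb(a_\omega/C')=c$. As $a_\omega$ is ranked, $a_\omega\ind_{Aa_{<n}}C'$ for some $n$. So $e\in\acl(Aa_{<n})$, and $e$ is ranked.

Let $\e$ be given by Lemma~\ref{lem:local} for $\tp(e/A)$. Suppose that $\sigma$ fixes $Aa$ and $d(e,\sigma e)<\e$. Then $e$ and $\sigma e$ are interalgebraic over $A$, so $\sigma C=C$. By Lemma~\ref{lem:rigid}, $\sigma e=e$. By homogeneity, distinct realizations of $\tp(e/Aa)$ are at least $\e$ apart.
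\end{proof}

A type over $A$ is \emph{one-based} if $\Cb(\bar a/B)\subseteq\acl(A\bar a)$ for every finite tuple $\bar a$ of its realizations and every algebraically closed $B\supseteq A$.

\begin{cor}\label{cor:onebased}
If $T$ has no non-algebraic crisp imaginary types, then every ranked type is one-based. \qed
\end{cor}

The rank hypothesis cannot be dropped. Infinite-dimensional Hilbert space has no non-algebraic crisp imaginary types (see the discussion after \cite[Cor.~1.6]{H2}). It is not one-based, since the projection of a vector to a subspace need not be algebraic over the vector.

\subsection{Regular types}\label{sec:regular}

For regular types no rank hypothesis is needed. In this subsection $T$ is stable and $p$ is a type over an algebraically closed set $A$, which we suppress from the notation. We assume that $p$ is \emph{regular}: it is non-algebraic, and whenever $x,y\in X_p$ are such that $x\ind B$ and $y$ forks with $B$, we have $x\ind_B y$. Minimal types are regular.

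Let $\Cl(B)$ be the class of elements $e$ such that, for all $B'\supseteq B$ and $x\in X_p$, if $x\ind B'$ then $x\ind B'e$. We will use three properties of this operator.
\begin{enumerate}
\item[(a)] If $x\in X_p$ and $x\ind B$, then $x\ind\Cl(B)$. The class $\Cl(B)$ is algebraically closed, and $B_1\subseteq\Cl(B)$ implies $\Cl(B_1)\subseteq\Cl(B)$.
\item[(b)] An element of $X_p$ is in $\Cl(B)$ if and only if it forks with $B$.
\item[(c)] If $e\in\Cl(BZ)$ and $Z\ind_B e$, then $e\in\Cl(B)$.
\end{enumerate}
Property (a) follows by adding elements of $\Cl(B)$ to $B'$ one at a time and using finite character. Property (b) is regularity. For (c), suppose $B'\supseteq B$ and $x\ind B'$. Conjugate $Z$ over $Be$ so that $Z\ind_B B'xe$. Then $x\ind B'Z$, and so $x\ind B'Ze$.

The operator $\cl(Z)=X_p\cap\Cl(Z)$ is a pregeometry on $X_p$. It is \emph{locally modular} if its localization at a point is modular.

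\begin{lem}\label{lem:regular}
Let $x,y\in X_p$, let $\bar z$ be a finite independent tuple from $X_p$, and let $c=\Cb(xy/\Cl(\bar z))$. There is $e\in c$ such that $c\subseteq\Cl(e)$ and $\tp(e/xy)$ is crisp.
\end{lem}
\begin{proof}
Let $\bar u$ be a maximal subtuple of $\bar z$ with $\bar u\ind c$, and let $\bar w$ be the rest of $\bar z$. Each $w\in\bar w$ forks with $c$ over $\bar u$. Choose $e\in c$ such that each $w$ already forks with $e$ over $\bar u$. Then $c\subseteq\Cl(\bar u\bar w)\subseteq\Cl(\bar ue)$, so $c\subseteq\Cl(e)$ by (c). Since $\Cl(e)\subseteq\Cl(\bar z)$, it follows that $c=\Cb(xy/\Cl(e))$.

By Lemma~\ref{lem:open} there is $\e>0$ such that each $w\in\bar w$ forks over $\bar u$ with every $e'$ satisfying $d(e,e')<\e$. Fix such an $e'$, and conjugate $\bar u\bar w$ over $e$ so that $\bar u\bar w\ind_e e'$. Then $\bar u\ind ee'$ and $e\in\Cl(\bar u\bar w)\subseteq\Cl(\bar ue')$. So $e\in\Cl(e')$ by (c). If $e'\equiv e$, the roles of $e$ and $e'$ can be exchanged, and $\Cl(e)=\Cl(e')$.

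Hence an automorphism that fixes $xy$ and moves $e$ by less than $\e$ maps $\Cl(e)$ onto itself. By Lemma~\ref{lem:rigid} it fixes $e$.
\end{proof}

\begin{thm}\label{thm:regular}
If the regular type $p$ is not locally modular, then there are $x,y\in X_p$ and an element $e$, definable over a small subset of $X_p$, such that $\tp(e/xy)$ is non-algebraic and crisp. In particular, in a stable theory with no non-algebraic crisp imaginary types, every regular type is locally modular.
\end{thm}
\begin{proof}
Suppose there are no such $x$, $y$ and $e$. The element $e$ in Lemma~\ref{lem:regular} is definable over a small subset of $X_p$ by Fact~\ref{f:cb}(3), so it is algebraic over $xy$. Thus we always have $c\subseteq\Cl(xy)$ in that lemma.

Fix $z\in X_p$. By \cite[Lem.~8.1.13]{Ma}, to show that the localization at $z$ is modular it is enough to prove the following: if $Z\ni z$ is closed and $y\in\cl(Zx)$, then $y\in\cl(z,y',x)$ for some $y'\in Z$. We may assume that $Z=\cl(\bar z)$ for a finite independent tuple $\bar z$, that $x\notin Z$, and that $y\notin\cl(z,x)$. In particular $z,x,y$ are independent.

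Let $c=\Cb(xy/\Cl(\bar z))$, so that $c\subseteq\Cl(\bar z)\cap\Cl(xy)$. By (a), each of $x$ and $z$ is independent from $c$. By stationarity there is $y'$ with $zy'\equiv_c xy$. Since $xy\ind_c\bar z$ and $y$ forks with $\bar zx$, the element $y$ forks with $cx$. Hence $y'$ forks with $cz$, which gives $y'\in Z\cap\cl(z,x,y)$.

We have $y'\notin\cl(z)$ because $x\ind y$. It follows that $y'\notin\cl(z,x)$, since otherwise exchange would give $x\in\cl(z,y')\subseteq Z$. By exchange, $y\in\cl(z,y',x)$.
\end{proof}

\section{The trichotomy}\label{sec:trich}

In this section $T$ is stable and $p$ is a minimal type over an algebraically closed set $A$. Here $\cl(Z)=X_p\cap\acl(AZ)$. A \emph{point} is a closed subset of dimension $1$.

\subsection{Local modularity}

By Lemma~\ref{lem:local}, the component of $b\in X_p$ lies in $\cl(b)$. So if $b\ind_A B$, every element of this component realizes the unique non-forking extension of $p$ to $AB$. Therefore $p$ and its non-forking extensions have isometric components.

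\begin{lem}\label{lem:descend}
Suppose that $B\supseteq A$, that $e\in\dcl(BI)$ for some small $I\subseteq X_p$, and that $\tp(e/B)$ is non-algebraic and crisp. Then the components of $p$ are compact.
\end{lem}
\begin{proof}
By compactness, there is a finite $I_0\subseteq I$ such that $\tp(e/BI_0)$ implies $d(x,e)<1$. Since $\tp(e/B)$ is crisp, $e\in\dcl(BI_0)$. Adding the elements of $I_0$ one at a time, we find $B'\supseteq B$ and $b\in I_0$ with $e\in\acl(B'b)\setminus\acl(B')$. Then $b\ind_A B'$, and $b\in\acl(B'e)$ by minimality. By Proposition~\ref{prop:components}, the components of $\tp(b/B')$ are compact. So are those of $p$.
\end{proof}

Together with Theorem~\ref{thm:regular}, this gives the following.

\begin{prop}\label{prop:locmod}
If the components of $p$ are not compact, then $p$ is locally modular. \qed
\end{prop}

\subsection{Sliding along components}

For a finite-dimensional closed set $F\subseteq X_p$, let $\Aut(F)$ be the group of permutations of $F$ that are elementary over $A$. It is a group of isometries, so it is a topological group under pointwise convergence. Write $G_F$ for its identity component.

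\begin{lem}\label{lem:groups}
Let $x_1,\dots,x_n$ be a basis of $F$, and let $P_i=\cl(x_i)$.
\begin{enumerate}
\item If $K_1,\dots,K_n\subseteq F$ are compact, then $\{\sigma\in\Aut(F):\sigma x_i\in K_i\text{ for all }i\}$ is compact. In particular, $\Aut(F)$ is locally compact.
\item The group $G_F$ maps each point of $F$ onto itself. Restriction gives an open continuous surjection $G_F\to G_{P_1}\times\dots\times G_{P_n}$ with compact kernel.
\item If the components of $p$ are not compact, then $G_P$ is not compact for any point $P$.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), fix $y\in F$ and consider the set of $y'$ such that $\bar x'y'\equiv_A\bar xy$ for some $\bar x'\in\prod_i K_i$. This set is type-definable and contained in $F$, so it is compact. By Tychonoff's theorem, the elementary maps $\sigma:F\to F$ with $\sigma x_i\in K_i$ form a compact space. Each of them is onto, since its image is a closed subset of $F$ of dimension $n$. Local compactness now follows from Lemma~\ref{lem:local}, which shows that each $x_i$ has a compact neighbourhood in $X_p$ contained in $P_i$.

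For (2), the setwise stabilizer of a point is an open subgroup by Lemma~\ref{lem:local}, so it contains $G_F$. Let $H$ be the open subgroup preserving every $P_i$, and let $\rho:H\to\prod_i\Aut(P_i)$ be restriction. The sets $P_i$ are independent over $A$ and their types over $A$ are stationary. So the union of elementary permutations of the $P_i$ is elementary, and it extends to an element of $H$. Thus $\rho$ is onto. By (1) it is proper, and hence closed. A closed continuous surjective homomorphism is a quotient map, so it is open. By \cite[Thm.~7.12]{HR}, $\rho(G_F)$ is dense in $\prod_iG_{P_i}$. It is also closed. So the restriction of $\rho$ to $G_F$ is a proper surjection onto $\prod_iG_{P_i}$, and it is open for the same reason as before.

For (3), let $P=\cl(x)$. The orbit map $\sigma\mapsto\sigma x$ from $\Aut(P)$ to $P$ is onto, and it is proper by (1). So it is a quotient map, and being an orbit map it is open. If $G_P$ were compact, then $\Aut(P)$ would have a compact open subgroup by van Dantzig's theorem. The orbit of $x$ under this subgroup would be compact and open in $X_p$, and the component of $x$ would be compact.
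\end{proof}

For a topological group $G$, let $\Hom(G,\R)$ be the real vector space of continuous homomorphisms to $\R$. Every such homomorphism vanishes on every subgroup with compact closure.

\begin{lem}\label{lem:rep}
Suppose that the components of $p$ are not compact and that every line has at least three points. Let $F$ be a closed set of dimension $3$. There are an integer $k\geq1$, a real vector space $\Lambda$, and a $k$-dimensional subspace $\Lambda_P\subseteq\Lambda$ for each point $P$ of $F$, such that
\begin{enumerate}
\item if $P,Q,R$ are not collinear, then $\Lambda=\Lambda_P\oplus\Lambda_Q\oplus\Lambda_R$, and
\item if $P\neq Q$ and $R$ is on the line through $P$ and $Q$, then $\Lambda_R\subseteq\Lambda_P+\Lambda_Q$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\Lambda=\Hom(G_F,\R)$, and let $\Lambda_P$ be the pullback of $\Hom(G_P,\R)$ along the restriction map $G_F\to G_P$. Then (1) follows from Lemma~\ref{lem:groups}(2).

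For (2), let $N\leq G_F$ be the pointwise stabilizer of $P\cup Q$. By Lemma~\ref{lem:groups}(2), $\Lambda_P+\Lambda_Q$ consists of the homomorphisms that vanish on $N$. Each element of $R$ is algebraic over $APQ$, so the image of $N$ in $G_R$ has compact closure by Lemma~\ref{lem:groups}(1). Hence every member of $\Lambda_R$ vanishes on $N$.

The groups $G_P$ are all isomorphic, so it remains to show that one of the spaces $\Hom(G_P,\R)$ has finite positive dimension. Let $P,Q,R$ be distinct points on a line $L$, and let $N_P,N_Q,N_R$ be their pointwise stabilizers in $G_L$. These are closed normal subgroups. By Lemma~\ref{lem:groups}(2), any two of them have compact intersection, $N_QN_R=G_L$, and $N_P$ maps onto $G_Q$. Put
\[
K=(N_P\cap N_Q)(N_P\cap N_R),
\]
a compact normal subgroup of $G_L$. Modulo $K$, the group $N_P$ commutes with both $N_Q$ and $N_R$, so it is central. Therefore the quotient of $G_Q$ by the image of $K$ is abelian. This quotient is connected and locally compact, so it is the product of some $\R^k$ with a compact group \cite[Thm.~9.14]{HR}. By Lemma~\ref{lem:groups}(3), $k\geq1$. Thus $\Hom(G_Q,\R)$ has dimension $k$.
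\end{proof}

The next step is the classical coordinatization argument of von Staudt and von Neumann. We include the computation.

\begin{lem}\label{lem:ring}
Let $D$ be a division ring. If the points of the projective plane over $D$ are assigned $k$-dimensional real spaces as in Lemma~\ref{lem:rep}, then $D$ embeds in $M_k(\R)$.
\end{lem}
\begin{proof}
Write points as $vD$ with $v\in D^3$, let $v_1,v_2,v_3$ be a basis, and let $W_i=\Lambda_{v_iD}$. For $i<j$ and $\alpha\in D$, the space assigned to $(v_i-v_j\alpha)D$ lies in $W_i\oplus W_j$ and meets $W_j$ trivially. So it is $\{w-f_{ij}(\alpha)w:w\in W_i\}$ for a linear map $f_{ij}(\alpha):W_i\to W_j$. If $\alpha\neq0$, the space also meets $W_i$ trivially, and $f_{ij}(\alpha)$ is invertible.

The identity $v_1-v_3\beta\alpha=(v_1-v_2\alpha)+(v_2-v_3\beta)\alpha$ expresses a collinearity. Applying property (2) and cancelling the $W_2$-coordinate gives
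\[
f_{13}(\beta\alpha)=f_{23}(\beta)f_{12}(\alpha).\tag{$*$}
\]
Next let $v=v_1-v_2\alpha-v_3\beta$. The point $vD$ lies on the line through $(v_1-v_2\alpha)D$ and $v_3D$, and on the line through $(v_1-v_3\beta)D$ and $v_2D$. So
\[
\Lambda_{vD}=\{w-f_{12}(\alpha)w-f_{13}(\beta)w:w\in W_1\}.
\]
From $v_1-v_3(\alpha+\beta)=v+(v_2-v_3)\alpha$ we get, in the same way,
\[
f_{13}(\alpha+\beta)=f_{23}(1)f_{12}(\alpha)+f_{13}(\beta)=f_{13}(\alpha)+f_{13}(\beta).
\]
Three applications of $(*)$ show that $f_{13}(\beta)f_{13}(1)^{-1}f_{13}(\alpha)=f_{23}(\beta)f_{12}(\alpha)$, which equals $f_{13}(\beta\alpha)$. So $\alpha\mapsto f_{13}(1)^{-1}f_{13}(\alpha)$ is a unital ring homomorphism from $D$ to $\End(W_1)$. It is injective because $D$ is a division ring and $k\geq 1$.
\end{proof}

\subsection{The list of geometries}

A division ring $D$ embeds in some $M_k(\R)$ if and only if it has characteristic $0$, is finite-dimensional over its centre, and has size at most $2^{\aleph_0}$. Indeed, a subring of $M_k(\R)$ satisfies a polynomial identity by the Amitsur--Levitzki theorem, and a division ring with a polynomial identity is finite-dimensional over its centre by Kaplansky's theorem (see \cite{Ro}). Conversely, such a $D$ embeds in a matrix ring over its centre, and the centre embeds in $\mathbb{C}\subseteq M_2(\R)$. These conditions are unchanged when $D$ is replaced by its opposite ring.

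\begin{thm}\label{thm:trich}
Let $T$ be stable and let $p$ be a minimal type over an algebraically closed set $A$. Exactly one of the following holds.
\begin{enumerate}
\item A realization of $p$ is interalgebraic over $A$ with an imaginary whose type over $A$ is crisp.
\item The components of $p$ are not compact, and the geometry of $p$ is trivial.
\item The components of $p$ are not compact, and the localization of its geometry at a point is an infinite-dimensional projective geometry over a division ring $D$. The ring $D$ has characteristic $0$, is finite-dimensional over its centre, and has size at most $2^{\aleph_0}$.
\end{enumerate}
\end{thm}
\begin{proof}
By Proposition~\ref{prop:components}, (1) holds exactly when the components are compact. A trivial geometry has trivial localizations, so (2) and (3) are incompatible.

Suppose that the components are not compact and the geometry is not trivial. Take a circuit of size at least $3$ and an element $z\in X_p$ independent from it. The localization at $z$ is the geometry of the non-forking extension $q$ of $p$ to $\acl(Az)$. It is non-trivial by the choice of $z$, and it is modular by Proposition~\ref{prop:locmod}. So some line has at least three points. By stationarity all lines are conjugate, so they all do. By the Veblen--Young theorem, the geometry of $q$ is a projective geometry over a division ring $D$. The components of $q$ are not compact, so Lemmas~\ref{lem:rep} and \ref{lem:ring} embed $D$ in some $M_k(\R)$.
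\end{proof}

To pass from crisp types to interpretations we use the following.

\begin{fact}[{\cite{H1}, \cite[Prop.~1.9]{H2}}]\label{f:interp}
An $\omega$-stable theory in a countable language with a non-algebraic crisp imaginary type interprets an infinite discrete structure, possibly with parameters.
\end{fact}

\begin{cor}\label{cor:sm}
Let $T$ be a strongly minimal theory in a countable language that interprets no infinite discrete structure. Then its geometry is trivial, or is locally projective over a division ring of characteristic $0$ that is finite-dimensional over its centre. In particular, $T$ is locally modular.
\end{cor}
\begin{proof}
The theory $T$ is $\omega$-stable, and its generic type over $\acl(\varnothing)$ is minimal. Fact~\ref{f:interp} excludes case (1) of Theorem~\ref{thm:trich}.
\end{proof}

The restrictions on $D$ cannot be strengthened.

\begin{prop}\label{prop:examples}
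For every division ring $D\subseteq M_k(\R)$, there is a strongly minimal theory in a language of size $|D|$ that has no non-algebraic crisp imaginary types and whose geometry is projective over $D$. There is also such a theory with trivial geometry.
\end{prop}
\begin{proof}
Let $M$ be $\R^k$ as a $D$-vector space, with the metric $\min(1,\|x-y\|)$. The operations are Lipschitz. The home sort $V$ of the monster model is a $D$-vector space with a translation-invariant metric. Balls of radius less than $1$ in $M$ are totally bounded, so they acquire no new points in $V$. Hence $d(x,y)=1$ whenever $x-y\notin M$, and every $D$-linear bijection of $V$ fixing $M$ pointwise is an automorphism.

The ball of radius $\frac12$ about $0$ is compact and generates $M$, so $M\subseteq\acl(\varnothing)$. For small $B\subseteq V$, the span of $B\cup M$ is therefore algebraic over $B$. Its complement is not small, since $M$ is not compact, and all elements of the complement are conjugate over $B$. So the theory is strongly minimal, with the projective geometry of $V/M$.

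The component of a generic $a$ is $a+M$, which is not compact. Every imaginary is definable over a small set of real elements, and each of those is algebraic or generic. By Lemma~\ref{lem:descend}, there are no non-algebraic crisp imaginary types.

For the trivial geometry, take $k=1$ and keep only the metric. Then $V$ is a disjoint union of lines, which automorphisms can permute and translate independently. The closure of $B$ is $B+\R$, and the same argument applies.
\end{proof}

\section{Simplicity in finite rank}\label{sec:simple}

Say that $T$ has \emph{finite rank} if there is a finite bound on the SU-ranks of types in the home sort. We will show that in finite rank any instability can be used to mark a position inside a component, which produces a crisp type.

\begin{lem}\label{lem:limit}
If a set $Z$ of elements of one sort is not totally bounded, then for every $B$ the closure of $\{\tp(z/B):z\in Z\}$ contains a non-algebraic type.
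\end{lem}
\begin{proof}
Take an infinite $\eta$-separated sequence in $Z$ and a cluster point of its sequence of types over $B$. If this type had a compact set $K$ of realizations, then $d(x,K)$ would be a formula over $B$. So infinitely many terms of the sequence would lie within $\eta/4$ of $K$, which is impossible.
\end{proof}

\begin{prop}\label{prop:stationary}
Suppose that $T$ has finite rank and no non-algebraic crisp imaginary types. Then every minimal type $p$ over an algebraically closed set $A$ is stationary.
\end{prop}
\begin{proof}
Suppose not. Then $p$ has two non-forking extensions to some model. So there are a finite real tuple $b$, a formula $\varphi(x,y)$, and $a^0,a^1\in X_p$, each independent from $b$ over $A$, with $\varphi(a^0,b)=0$ and $\varphi(a^1,b)=1$. Below, $y$ ranges over the sort of $b$. Let $m$ be a finite bound for the ranks $\SU(y/A)$.

For $a\in X_p$, let $Z(a)$ be the set of $z$ in the component of $a$ such that $z\equiv_{Ay}a$ for every $y$ with $y\ind_A a$. By Lemma~\ref{lem:local}, $Z(a)\subseteq\acl(Aa)$.

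We claim that $Z(a)$ is totally bounded. Suppose it is not, for one and hence every $a\in X_p$. Let $a_0,\dots,a_m\in X_p$ be independent over $A$, and let $B=\acl(Aa_0\dots a_m)$. By Lemma~\ref{lem:limit}, choose $a'_0,\dots,a'_m$ in turn so that $\tp(a'_i/Ba'_{<i})$ is non-algebraic and is a limit of types of elements of $Z(a_i)$. Since $p$ is minimal, the $a_i$ and $a'_i$ together are independent realizations of $p$. By repeated use of the independence theorem, there is $y$ with $\varphi(a_i,y)=0$ and $\varphi(a'_i,y)=1$ for all $i$. In particular,
\[
\inf_y\,\max_{i\le m}\,\max\bigl(|\varphi(a_i,y)|,\ |1-\varphi(a'_i,y)|\bigr)<\tfrac12 .
\]
This is an open condition. So we can replace $a'_m,a'_{m-1},\dots,a'_0$, in this order, by elements $z_i\in Z(a_i)$ while keeping it true. This is possible because, when $a'_i$ is replaced, all the other arguments lie in $Ba'_{<i}$.

We obtain $y$ with $\varphi(a_i,y)\neq\varphi(z_i,y)$ for every $i$. By the definition of $Z(a_i)$, each $a_i$ forks with $y$ over $A$, and so lies in $\acl(Ay)$. Then $\SU(y/A)\geq m+1$, a contradiction. This proves the claim.

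Now fix $a\in X_p$. For each $z$ in the component of $a$ but outside $Z(a)$, choose $y_z\ind_A a$ with $z\not\equiv_{Ay_z}a$. Conjugating over $\acl(Aa)$, we may take the $y_z$ to be independent over $\acl(Aa)$. Then the set $Y$ of all $y_z$ satisfies $Y\ind_A a$, so $\tp(a/AY)$ is non-algebraic. The component of $a$ in this type is a closed set contained in $Z(a)$, so it is compact. Proposition~\ref{prop:components} now gives a non-algebraic crisp imaginary type, contrary to assumption.
\end{proof}

\begin{thm}\label{thm:finite}
A simple continuous theory of finite rank with no non-algebraic crisp imaginary types is stable, and all of its types of real tuples are one-based.
\end{thm}
\begin{proof}
Real tuples have finite rank, so the second statement follows from Corollary~\ref{cor:onebased}. For the first, we show by induction on $n$ that every type $\tp(a/A)$ of rank $n$ over an algebraically closed set is stationary. The case $n=0$ is trivial.

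For $n\geq1$, take an algebraically closed $B\supseteq A$ with $\SU(a/B)=n-1$, and let $C=\acl(A\cup\Cb(a/B))$. Then $\SU(a/C)=n-1$, and $C\subseteq\acl(Aa)$ by Corollary~\ref{cor:onebased}. By additivity of finite SU-rank, every element of $C$ has rank at most $1$ over $A$. So $\tp(C/A)$ is stationary by Proposition~\ref{prop:stationary}, and $\tp(a/C)$ is stationary by induction.

Let $A'\supseteq A$, and let $a_1,a_2$ realize non-forking extensions of $\tp(a/A)$ to $A'$. Choose $C_i$ with $a_iC_i\equiv_A aC$. Since $C_i\subseteq\acl(Aa_i)$, we have $a_iC_i\ind_A A'$. After conjugating over $A'$ we may assume that $C_1=C_2$. Then $a_i\ind_{C_1}A'$ for both $i$, and $a_1\equiv_{C_1}a_2$. Hence $a_1\equiv_{A'}a_2$.
\end{proof}

\section{Stronger conclusions}\label{sec:further}

The proof of Proposition~\ref{prop:stationary} needs one bound on the ranks of all elements of a sort. Corollary~\ref{cor:onebased} needs only that each type be ranked. We do not know whether the difference matters.

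\begin{quest}
Is there an unstable simple theory with no non-algebraic crisp imaginary types in which all types of real tuples are ranked?
\end{quest}

Outside $\omega$-stable theories we have produced crisp types, not interpretations. The two notions differ even for weakly minimal theories \cite[Sec.~1.3]{H2}. The example there has trivial geometry, and Buechler's dichotomy suggests that the difference may disappear once the geometry is rich enough.

\begin{quest}
Does every weakly minimal continuous theory that is not one-based interpret an infinite discrete structure?
\end{quest}

Finally, the restriction on division rings in Theorem~\ref{thm:trich} comes from local compactness, which can fail for regular types that are not ranked.

\begin{quest}
Which division rings coordinatize regular types in stable theories with no non-algebraic crisp imaginary types? Can one of them have positive characteristic?
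\end{quest}

\end{document}
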